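# Singular moduli of flat conformal structures on closed hyperbolic 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kapovich conjectured in 1994 that the space of flat conformal structures on a closed hyperbolic 3-manifold is smooth at the hyperbolic structure. Andersson asked whether this space is parametrized by flat spacetimes, as it is in dimension 2+1. We disprove the conjecture and answer the question negatively. Sixteen copies of any compact right-angled polyhedron can be glued into a closed manifold whose deformation space is not even a topological manifold. The obstruction is a quartic form. If a manifold contains crossing closed totally geodesic surfaces, every real quartic form is a restriction of this obstruction in some finite cover. The same results hold for anti-de Sitter deformations.

## 1. Introduction

Let $M=\Gamma\backslash\mathbb H^3$ be a closed oriented hyperbolic 3-manifold, and let $V=\mathbb R^{3,1}$. The future complete, maximal globally hyperbolic flat spacetimes with Cauchy surface $M$ and linear holonomy $\Gamma$ are parametrized by $H^1(M;V)$ [An1, Bo]. Put
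$$G_+=SO_0(4,1),\qquad G_-=SO_0(3,2),\qquad \mathcal X_\pm(M)=\operatorname{Hom}(\Gamma,G_\pm)/G_\pm ,$$
and let $\rho_0:\Gamma\to G_\pm$ be the inclusion. Near $[\rho_0]$, the space $\mathcal X_+$ parametrizes marked flat conformal structures on $M$, or equivalently de Sitter spacetimes [Sc1]. The space $\mathcal X_-$ parametrizes anti-de Sitter spacetimes [BM]. Both have Zariski tangent space $H^1(M;V)$.

For surfaces, the corresponding moduli spaces are manifolds, and they are identified with one another by Wick rotation along the cosmological time [Me, BB]. In his paper on simplicial flat spacetimes, Andersson [An2] asked how much of this picture survives in higher dimensions. Belraouti [Be] has since determined the metric limit of constant mean curvature foliations at the singularity. Andersson also asked whether flat $(3+1)$-dimensional spacetimes parametrize flat conformal structures. He observed that this would prove the following conjecture.

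**Conjecture** (Kapovich [K1]; see also [K2, §11]). *The space $\mathcal X_+(M)$ is smooth at $[\rho_0]$.*

### Previous results

Johnson and Millson [JM] showed that the analogous statement fails for hyperbolic manifolds of dimension at least 4, because of a quadratic obstruction. In dimension 3 that obstruction always vanishes. Kapovich [K1] proved smoothness for cocompact reflection groups, and many Dehn fillings are locally rigid [K1, Sc2, FP]. Deformations supported on branched totally geodesic surfaces were constructed in [Ta] and, infinitesimally, in [BS, Mo].

Singularities were known at other representations of hyperbolic 3-manifold groups [KM], and obstructed deformations were found by computer for the target $SL_4(\mathbb R)$ [CLT]. To our knowledge, no obstructed class in $H^1(M;V)$ was known for any closed $M$.

### New results

**Theorem A.** *Let $P\subset\mathbb H^3$ be any compact right-angled polyhedron, for example the regular right-angled dodecahedron. There is a closed oriented hyperbolic 3-manifold $M$, tiled by 16 copies of $P$, with the following property. For both signs, no neighbourhood of $[\rho_0]$ in $\mathcal X_\pm(M)$, and no neighbourhood of $\rho_0$ in $\operatorname{Hom}(\Gamma,G_\pm)$, is a topological manifold.*

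So the conjecture is false, and Andersson's parametrization does not exist even as a local homeomorphism.

In §2 we define a quartic form $Q$ on $H^1(M;V)$ whose differential is the leading obstruction to deformation. Call a plane in $\mathbb H^3$ *closed* if its stabilizer in $\Gamma$ acts cocompactly on it.

**Theorem B.** *Suppose that two distinct closed planes intersect. For every real quartic form $\Phi$ on $\mathbb R^m$ there are a finite cover $M'\to M$ and a linear injection $\iota:\mathbb R^m\to H^1(M';V)$ with $Q\circ\iota=\Phi$. The image of $\iota$ consists of linear combinations of bending classes of embedded totally geodesic surfaces.*

The hypothesis holds for every $M$ commensurable with a reflection orbifold. By density of the commensurator, it also holds for every arithmetic $M$ containing an immersed closed totally geodesic surface.

To state the consequence for spacetimes, let $\varepsilon=\pm1$ and let $G_\varepsilon$ act on $V\oplus\mathbb Re_4$, where $\langle e_4,e_4\rangle=\varepsilon$. The orbit of $e_4$ is de Sitter or anti-de Sitter space, with tangent space $V$ at $e_4$. Call $[\tau]\in H^1(\Gamma;V)$ a *limit class* if there are $\rho_k\to\rho_0$ in $\operatorname{Hom}(\Gamma,G_\varepsilon)$ and $t_k\downarrow0$ such that
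$$t_k^{-1}\big(\rho_k(\gamma)e_4-e_4\big)\longrightarrow\tau(\gamma)\qquad(\gamma\in\Gamma).$$
This says that the actions $\rho_k$, magnified at $e_4$, converge to the holonomy of the flat spacetime $[\tau]$. Every class tangent to a path of representations is a limit class.

**Corollary C.** *Under the hypothesis of Theorem B, for every $m\ge1$ there is a finite cover $M'$ such that, for both signs:*

1. *the limit classes lie in a proper algebraic cone, which meets some $m$-dimensional subspace only at $0$;*
2. *$\mathcal X_\pm(M')$ is singular at $[\rho_0]$, even with its reduced structure, and its dimension there is at most $\dim H^1(M';V)-m$.*

Thus a generic flat spacetime over $M'$ is not a limit of de Sitter or anti-de Sitter spacetimes in this sense.

Theorem A is proved in §3 by a calculation on the polyhedron and Smith theory. Theorem B is proved independently in §4, by expressing $Q$ through twisted linking numbers of closed geodesics.

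## 2. The quartic obstruction

### 2.1. Notation and standard facts

Give $V$ the signature $(-,+,+,+)$ and view $\mathbb H^3$ as the hyperboloid. Identify $\mathfrak h=\mathfrak{so}(V)$ with $\Lambda^2V$ by $(u\wedge v)w=\langle v,w\rangle u-\langle u,w\rangle v$. The induced form on $\Lambda^2V$ satisfies $\langle\xi,u\wedge v\rangle=\langle\xi v,u\rangle$. Via $v\mapsto v\wedge e_4$, the Lie algebra of $G=G_\varepsilon$ is $\mathfrak g=\mathfrak h\oplus V$, with
$$[\xi,v]=\xi v,\qquad [u,v]=-\varepsilon\,u\wedge v .$$

Isometries act on vector-valued forms on $\mathbb H^3$ through both the form and its values. A form on $M$ is a $\Gamma$-invariant form on $\mathbb H^3$. For $V$-valued forms, $\alpha\wedge\alpha'$ denotes the $\mathfrak h$-valued form obtained by wedging both forms and values. This product is *symmetric* on 1-forms. We write $\langle\alpha\wedge\alpha'\rangle$ for the scalar form obtained by pairing the values instead. Norms at $x\in\mathbb H^3$ come from $|v|_x^2=\langle v,v\rangle+2\langle v,x\rangle^2$.

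The Bochner formula behind Weil rigidity ([MM]; see also [HK]) gives a constant $C_0$, independent of $M$, such that
$$\|b\|_{L^2}\le C_0\big(\|db\|_{L^2}+\|d^*b\|_{L^2}\big)\qquad\text{for all } b\in\Omega^1(M;\mathfrak h).$$
Hence $H^1(M;\mathfrak h)=0$, and $H^2(M;\mathfrak h)=0$ by duality. Let $D$ be $d^*$ composed with the Green operator. Every closed $\varphi\in\Omega^2(M;\mathfrak h)$ then satisfies
$$dD\varphi=\varphi,\qquad \|D\varphi\|_{L^2}\le C_0\|\varphi\|_{L^2}.\tag{2.1}$$

We recall the Kuranishi model (see [GM]), identifying cohomology classes with harmonic forms. For $h$ in a small ball $U\subset H^1(M;\mathfrak g)=H^1(M;V)$, the equation $\omega=h-\frac12D[\omega,\omega]$ has a unique small solution $\omega(h)$, analytic in $h$. Let $\kappa(h)\in H^2(M;V)$ be the harmonic part of $\frac12[\omega(h),\omega(h)]$, and put $\mathcal K=\kappa^{-1}(0)$. Since $H^0(M;\mathfrak g)=0$, the following hold.

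* The connection $d+\omega(h)$ is flat exactly when $h\in\mathcal K$. We denote its holonomy by $\rho_h$.
* Each flat connection near $d$ is carried to some $d+\omega(h)$ by a unique small gauge transformation. The point $h$ depends smoothly on the connection, and to first order it is the harmonic projection.
* The map $(g,h)\mapsto g\rho_hg^{-1}$ identifies a neighbourhood of $(1,0)$ in $G\times\mathcal K$ with a neighbourhood of $\rho_0$ in $\operatorname{Hom}(\Gamma,G)$.

The maps $\omega$ and $\kappa$, and the gauge fixing, are equivariant under all isometries of $M$. The representation $\rho_0$ has trivial centralizer in $G$ and preserves no nonzero complex isotropic subspace. So $G$ acts freely and properly near it [JM, §1], and $(\mathcal K,0)$ is the germ of $\mathcal X_\varepsilon(M)$ at $[\rho_0]$.

### 2.2. The form $Q$

For closed $\varphi,\psi\in\Omega^2(M;\mathfrak h)$ define
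$$\operatorname{Lk}(\varphi,\psi)=\int_M\langle b\wedge\psi\rangle,\qquad\text{where } db=\varphi .$$
Both forms are exact, so by Stokes' theorem this is symmetric and independent of $b$. For closed $\alpha\in\Omega^1(M;V)$ put
$$Q(\alpha)=\operatorname{Lk}(\alpha\wedge\alpha,\ \alpha\wedge\alpha).$$
This is the usual Massey product construction. Up to a constant, $Q$ is the leading term of the Chern–Simons functional on the Kuranishi slice.

**Proposition 2.1.** *The number $Q(\alpha)$ depends only on the class of $\alpha$. For $z\in H^1(M;V)$,*
$$\int_M\langle z\wedge\kappa(h)\rangle=-\frac{\varepsilon}{8}\,dQ_h(z)+O(|h|^4|z|).\tag{2.2}$$
*Every limit class is a critical point of $Q$.*

*Proof.* We have $dQ_\alpha(z)=4\operatorname{Lk}(\alpha\wedge\alpha,\alpha\wedge z)$. If $z=ds$, then $\alpha\wedge z=-d(\alpha\wedge s)$. Writing $\alpha=\sum a_i\otimes u_i$ with scalar 1-forms $a_i$, we get
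$$\langle(\alpha\wedge s)\wedge(\alpha\wedge\alpha)\rangle=\sum a_i\wedge a_j\wedge a_k\,\big(\langle u_i,u_j\rangle\langle s,u_k\rangle-\langle u_i,u_k\rangle\langle s,u_j\rangle\big)=0 .$$
Thus $dQ_\alpha(ds)=0$ for every closed $\alpha$, which proves the first assertion.

Put $b=D(h\wedge h)$. Then $\omega(h)=h+\frac\varepsilon2b+O(|h|^3)$. The form $[h,h]$ is exact, and $[b,h]$ is closed by the Jacobi identity. So $\kappa(h)$ is the class of $\frac\varepsilon2[b,h]$, up to $O(|h|^4)$. The pointwise identity $\langle z\wedge[b,h]\rangle=-\langle b\wedge(z\wedge h)\rangle$ now gives (2.2).

Let $\rho_k$ and $t_k$ define a limit class $[\tau]$. Conjugating by elements of $SO_0(3,1)$ that tend to $1$ does not change $\tau$. We may therefore assume $\rho_k=\exp(v_k)\rho_{h_k}\exp(-v_k)$, with $(v_k,h_k)\to0$ in $V\times\mathcal K$.

For $\gamma$ in a finite generating set, define $\rho_h(\gamma)$ for all $h\in U$ by parallel transport along a fixed loop. Consider the smooth map
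$$(v,h)\longmapsto\big(\exp(v)\rho_h(\gamma)\exp(-v)e_4-e_4\big)_\gamma .$$
Up to signs, its derivative at $0$ is the isomorphism $V\oplus H^1(M;V)\to Z^1(\Gamma;V)$ given by coboundaries and periods. Hence $h_k/t_k\to\pm[\tau]$. Dividing (2.2) at $h_k$ by $t_k^3$ gives $dQ_{[\tau]}=0$. ∎

### 2.3. Bending forms

Fix a smooth odd function $f$ equal to $\frac12$ on $[\delta,\infty)$, where $\delta>0$ is small. For a plane $\Pi$ with unit normal $n\in V$, put
$$f_n(x)=f(\langle x,n\rangle),\qquad \alpha_\Pi=df_n\otimes n .$$
This closed form is supported near $\Pi$, does not depend on the sign of $n$, and satisfies $\alpha_\Pi\wedge\alpha_\Pi=0$.

In a locally finite family of planes invariant under a cocompact group, disjoint members are uniformly separated. Indeed, a point close to two of them can be translated into a fixed compact set. We always take $\delta$ so small that disjoint planes in the family under consideration have forms with disjoint supports.

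If $\alpha$ is a $\Gamma$-invariant weighted sum of the forms $\alpha_\Pi$ over pairwise disjoint planes, then $d\alpha=0$ and $\alpha\wedge\alpha=0$. So $d+s\alpha$ is flat for every $s$. This is the bending of [JM], and we call $[\alpha]$ a *bending class*.

## 3. Proof of Theorem A

### 3.1. The manifold

For a face $F$ of $P$, let $n_F$ be its outward unit normal and $r_F$ its reflection. Let $W$ be the group generated by the $r_F$. We use these standard properties of compact right-angled polyhedra (see [Vi]).

* **(P1)** Three faces meet at each vertex. Two faces either share one edge or lie in disjoint planes. In the second case $\langle n_F,n_{F'}\rangle\ne0$.
* **(P2)** Three pairwise adjacent faces share a vertex.
* **(P3)** In a cycle of four successively adjacent faces, some opposite pair is adjacent.

All faces have at least five sides, so by Euler's formula some face $F_0$ is a pentagon. Let $F_1,\dots,F_5$ be its neighbours in cyclic order, with these five indices read cyclically. Write $n_0,\dots,n_5$ for the normals. Call these six faces *white* and all other faces *black*. Define a character $\chi:W\to\{\pm1\}$ by
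$$\chi(r_F)=+1\ \ (F\text{ white}),\qquad \chi(r_F)=-1\ \ (F\text{ black}).$$

Let $\Gamma$ be any torsion-free normal subgroup of $W$ of 2-power index contained in $\ker\chi\cap\ker\det$. We prove the conclusion of Theorem A for $M=\Gamma\backslash\mathbb H^3$.

There is such a subgroup of index 16. By the four colour theorem, label the faces by the four vectors of odd weight in $(\mathbb Z/2)^3$ so that adjacent faces have different labels. Any three labels form a basis. So the kernel $\Gamma_1$ of the resulting map $W\to(\mathbb Z/2)^3$ is torsion-free, preserves orientation, and has index 8. The character $\chi$ is nontrivial, but trivial on the three reflections at a vertex of $F_0$, so it does not factor through $W/\Gamma_1$. Thus $\Gamma_1\cap\ker\chi$ has index 16.

### 3.2. A combinatorial lemma

For a black face $F$, let $I(F)$ be the set of $i\in\{1,\dots,5\}$ such that $F$ is adjacent to $F_i$. By (P2) and (P3), this set is empty, a singleton, or a pair $\{i,i+1\}$. Call $F$ *remote* if $I(F)=\emptyset$.

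The edge $F_i\cap F_{i+1}$ joins a vertex $p_i$ of $F_0$ to a vertex $q_i$. The third face at $q_i$ is the unique black face $C_i$ with $I(C_i)=\{i,i+1\}$. Every vertex other than the $p_i$ and $q_i$ lies on at least two black faces.

A *chord* is an edge $F\cap F'$ between black faces such that $I(F)$ and $I(F')$ are nonempty and disjoint.

**Lemma 3.1.** *Given a nonempty set of chords, some face $F$ with $|I(F)|=1$ contains exactly one of them.*

*Proof.* The white faces form a disc, and the black faces form the complementary disc. For each black face that is not remote, mark a point of the common boundary circle and give it a position in $\mathbb R/5\mathbb Z$, as follows. If $I(F)=\{i\}$, mark the midpoint of $F\cap F_i$, with position $i$. For $C_i$, mark $q_i$, with position $i+\frac12$. The positions increase weakly and wind once as we go around the circle.

Represent a chord $F\cap F'$ by an arc in $F\cup F'$ joining the two marked points. These arcs can be drawn without crossings. They form a simple graph.

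By (P3), for a chord every element of $I(F)$ differs by $\pm2$ from every element of $I(F')$. There are therefore two possibilities:

* both positions are integers, differing by $\pm2$;
* one face is $C_i$ and the other has $I=\{i+3\}$, so the positions are antipodal.

In both cases the positions are at distance at least 2 in each direction. A cycle of noncrossing arcs visits its vertices in cyclic order, so it would require total length at least $6>5$. The graph is therefore a forest, and it has at least two leaves.

If the lemma failed, there would be two leaves $C_i\neq C_j$. Their arcs would join two different antipodal pairs of positions, and so would cross. ∎

### 3.3. Equivariant cohomology

For a character $\psi$ of $W/\Gamma$, say that a form or class $c$ has *type* $\psi$ if $w\cdot c=\psi(w)c$ for all $w\in W$. We indicate the type by a subscript.

Use the tiling of $\mathbb H^3$ by copies of $P$ as a cell structure. A cellular cochain of type $\psi$ is then the same as an ordinary cochain $c$ on $P$ satisfying
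$$r_F\,c(\sigma)=\psi(r_F)\,c(\sigma)\qquad\text{whenever }\sigma\subset F.\tag{3.1}$$
These cochains compute the cohomology of $M$ of type $\psi$. Forms give cochains by integration.

The set $W\cdot F$ is a disjoint union of planes, namely the translates of the plane $\Pi_F$ containing $F$. The stabilizer $W_F$ of $\Pi_F$ is generated by the reflections in $F$ and its neighbours. If $\psi$ is trivial on $W_F$, put
$$\alpha_F^\psi=\sum_{w\in W/W_F}\psi(w)\,\alpha_{w\Pi_F}.$$
This bending form has type $\psi$. For small $\delta$ it equals $df_{n_F}\otimes n_F$ on $P$. Set
$$Y=\alpha_{F_0}^\chi .$$

**Lemma 3.2.** *We have $H^2(M;V)_1=0$, and $H^1(M;V)_\chi$ is the line spanned by $[Y]\neq0$.*

The first statement recovers Kapovich's smoothness theorem for $W$.

*Proof.* The space $H^2(M;V)_1$ is Poincaré dual to $H^1(M;V)_{\det}$. By (3.1), a 1-cochain of type $\det$ takes its value on the edge $F\cap F'$ in $\mathbb Rn_F\cap\mathbb Rn_{F'}=0$. This proves the first statement.

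For type $\chi$, condition (3.1) requires the value to lie in $\mathbb Rn_F$ when $F$ is black, and in $n_F^\perp$ when $F$ is white. A 1-cochain thus vanishes on black–black edges. A 0-cochain takes values in $\mathbb Rp_i$ at $p_i$ and in $\mathbb Rn_{C_i}$ at $q_i$, and it vanishes elsewhere.

Let $c$ be a 1-cocycle. If $I(F)=\{i\}$, the cocycle equation on $F$ gives $c(F\cap F_i)=0$. On $C_i$, the values on the two black–white edges cancel, so we can remove both by the coboundary of a 0-cochain at $q_i$. The value on the edge $p_iq_i$ lies in $\operatorname{span}(p_i,n_0)$. Using a 0-cochain at $p_i$, we make it $t_in_0$.

The values on edges of $F_0$ lie in $n_0^\perp$. The equation on $F_i$ therefore gives $c(F_0\cap F_i)=0$ and $t_i=t_{i-1}$. So the dimension is at most one.

The form $Y$ gives this normalized cocycle with $t_i=-\frac12$. If it were the coboundary of $u$, its vanishing on black–white edges would force $u(q_i)=0$. Its value on $p_iq_i$ would then lie in $\mathbb Rp_i$, which is false. ∎

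### 3.4. A nonzero linking number

**Lemma 3.3.** *There are closed forms $X,Z\in\Omega^1(M;V)$, with $X$ of type $1$, such that*
$$Y\wedge Z=Z\wedge Z=0,\qquad \operatorname{Lk}(X\wedge Y,\ X\wedge Z)\ne0 .$$

*Proof.* For $a\in\mathbb R^5$ put
$$X_a=\sum_{i=1}^5a_i\,\alpha^1_{F_i},\qquad b_a=D(X_a\wedge Y),\qquad c_a(\sigma)=\int_\sigma b_a .$$
Then $c_a$ is an $\mathfrak h$-valued 1-cochain of type $\chi$. Its sum around a face $F$ is $\int_FX_a\wedge Y$, which vanishes when $F$ is black. By (3.1), its values lie in the following spaces.

| Edge $F\cap F'$ | Space of values |
|---|---|
| both black | $\mathbb R\,n_F\wedge n_{F'}$ |
| $F$ black, $F'$ white | $n_F\wedge\{n_F,n_{F'}\}^\perp$ |
| both white | $\Lambda^2\big(\{n_F,n_{F'}\}^\perp\big)$ |

**Claim.** *For some $a$, the cochain $c_a$ is nonzero on an edge of a remote face.*

Suppose that $c=c_a$ vanishes on all such edges. We show that $a$ lies in a fixed subspace of dimension at most 3. We may change $c$ by coboundaries of type $\chi$, since this does not affect its sums around faces.

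*Step 1: black–black edges.* Suppose $i\in I(F)\cap I(F')$ for adjacent black faces $F,F'$. By (P2), $F\cap F'\cap F_i$ is a vertex. A 0-cochain may take any value in $\mathbb R\,n_F\wedge n_{F'}$ there, and $F\cap F'$ is the only black–black edge at this vertex. So we can arrange $c(F\cap F')=0$ for all these edges.

The only black–black edges on which $c$ can still be nonzero are chords. Let $I(F)=\{i\}$. The equation on $F$ has the form
$$n_F\wedge\Big(v+\sum_{F'}s_{F'}\,n_{F'}\Big)=0,\qquad v\perp n_F,\ n_i,$$
where the sum runs over the chords $F\cap F'$ and $c(F\cap F')=s_{F'}\,n_F\wedge n_{F'}$. The vector in parentheses is orthogonal to $n_F$, so it is zero. Pairing it with $n_i$ gives
$$\sum_{F'}s_{F'}\langle n_{F'},n_i\rangle=0 .$$
Each inner product is nonzero by (P1). So $F$ cannot contain exactly one chord on which $c\ne0$. By Lemma 3.1, $c$ vanishes on all chords.

*Step 2: black–white edges.* If $I(F)=\{i\}$, the equation on $F$ now gives $c(F\cap F_i)=0$. On $C_i$, the values on the two black–white edges cancel. They therefore satisfy (3.1) for all three faces at $q_i$, and a 0-cochain at $q_i$ removes both. Now $c$ is supported on white–white edges.

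*Step 3: the faces $F_i$.* Write $c(p_iq_i)=t_i\,p_i\wedge n_0$. On $P$ we have
$$X_a\wedge Y=\sum_ja_j\,df_{n_j}\wedge df_{n_0}\otimes n_j\wedge n_0 .$$
The integral of $df_{n_j}\wedge df_{n_0}$ over $F_i$ is $\pm\frac14$ for $j=i\pm1$, and zero otherwise. Use the splitting $\Lambda^2V=\Lambda^2(n_0^\perp)\oplus(n_0^\perp\wedge n_0)$. The second component of the equation on $F_i$ reads
$$t_i\,p_i-t_{i-1}\,p_{i-1}=\tfrac14\big(\pm a_{i+1}n_{i+1}\pm a_{i-1}n_{i-1}\big),\tag{3.2}$$
with signs independent of $a$.

The vectors $p_i$ and $n_{i+1}$ are linearly independent. So $(t_{i-1},a_{i-1})$ determines $(t_i,a_{i+1})$, and a solution $(a,t)$ of the linear system (3.2) is determined by $(a_1,a_2,t_1)$. Since $3<5$, the claim follows.

Now choose $a$, a remote face $R$, and an edge $\sigma=R\cap F'$ with $c_a(\sigma)\ne0$. The face $R$ and all its neighbours are black, so $\chi\det$ is trivial on $W_R$. Put
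$$X=X_a+\alpha^1_{F'},\qquad Z=\alpha_R^{\chi\det}.$$
The face $F'$ misses $F_0$, and $R$ misses all white faces. Hence $Y\wedge Z=0$, $X\wedge Y=X_a\wedge Y$, and $X\wedge Z=\alpha^1_{F'}\wedge Z$. Also $Z\wedge Z=0$, since $Z$ is a bending form.

The 3-form $\langle b_a\wedge(X\wedge Z)\rangle$ has type $\det$, so all copies of $P$ contribute equally to its integral. Thus
$$\operatorname{Lk}(X\wedge Y,X\wedge Z)=[W:\Gamma]\int_P\beta\wedge df_{n_{F'}}\wedge df_{n_R},\qquad \beta=\langle b_a,\ n_{F'}\wedge n_R\rangle .$$
The integrand is supported in a thin neighbourhood of $\sigma$, where $\beta$ is closed. This neighbourhood is foliated by arcs on which $\langle x,n_{F'}\rangle$ and $\langle x,n_R\rangle$ are constant. The arcs join the two faces at the ends of $\sigma$.

Each end face $F''$ is black. So the pullback of $b_a$ to $F''$ takes values in $n_{F''}\wedge V$, which is orthogonal to $n_{F'}\wedge n_R$. Thus $\beta$ pulls back to zero on both end faces, and by Stokes' theorem it has the same integral along every arc. Fubini's theorem gives
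$$\operatorname{Lk}(X\wedge Y,X\wedge Z)=\pm\tfrac14[W:\Gamma]\,\langle c_a(\sigma),\ n_{F'}\wedge n_R\rangle .$$
This is nonzero by the first row of the table. ∎

### 3.5. Conclusion

The finite 2-group $K=\ker\chi/\Gamma$ acts on $\mathcal K$. By Lemma 3.2, its fixed set $\mathcal K^K$ lies in $H^1(M;V)_1\oplus\mathbb R[Y]$. By the same lemma and the equivariance of $\kappa$, it contains the ball
$$\mathcal Y=U\cap H^1(M;V)_1 .$$

**(a)** *The sets $\mathcal K^K$ and $\mathcal Y$ differ in every neighbourhood of $0$.* The flat connections $d+sY$ are $K$-invariant. They give points $s[Y]+O(s^2)$ of $\mathcal K^K$, which lie outside $\mathcal Y$ for small $s\ne0$.

**(b)** *They coincide near $t[X]$, for all small $t\ne0$.* Since $\kappa$ vanishes on $\mathcal Y$, there is an analytic function $g$ with
$$\int_M\langle Z\wedge\kappa(h+s[Y])\rangle=s\,g(h,s)\qquad(h\in\mathcal Y).$$
The coefficient of $ss'$ in $Q(tX+sY+s'Z)$ is $8t^2\operatorname{Lk}(X\wedge Y,X\wedge Z)$. So by (2.2) and Lemma 3.3,
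$$g(t[X],0)=-\varepsilon t^2\operatorname{Lk}(X\wedge Y,X\wedge Z)+O(t^3)\ne0 .$$
Near $t[X]$, the equation $\kappa=0$ therefore forces $s=0$.

We now use two classical facts [Br, Ch. V, §16].

* *Smith theory.* When a finite 2-group acts on a topological manifold, each component of the fixed set is a cohomology manifold over $\mathbb Z/2$.
* *Invariance of domain.* A manifold embedded in such a cohomology manifold of the same dimension is open in it.

Suppose that $\mathbb R^k\times\mathcal K$ is a manifold near $0$ for some $k\ge0$. Let $K$ act trivially on $\mathbb R^k$, and choose an invariant open manifold neighbourhood of $0$. Its fixed set is real analytic, hence locally connected. The component of $0$ in the fixed set is a cohomology manifold, and by (b) its dimension is $k+\dim\mathcal Y$. By invariance of domain, it agrees with $\mathbb R^k\times\mathcal Y$ near $0$. This contradicts (a).

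The cases $k=0$ and $k=\dim G$ prove Theorem A. ∎

## 4. Proof of Theorem B

Let $\Pi,\Pi'$ be closed planes, with unit normals $n,n'$, meeting at angle $\theta\in(0,\pi)$ along a line $\ell$. The main step is the following.

**Proposition 4.1.** *There is a constant $c_0\ne0$ with the following property. For every $N\geq 1$, there are finite covers of $M$ containing $4N$ embedded closed totally geodesic surfaces, with bending forms $\alpha_i$, such that the polynomial $Q(\sum s_i\alpha_i)$ is arbitrarily close to*
$$Q_0(s)=c_0\sum_{i=1}^N s_{4i-3}\,s_{4i-2}\,s_{4i-1}\,s_{4i}.$$

We compute linking numbers first in $\mathbb H^3$, then in a Schottky manifold, and finally in a finite cover of $M$.

### 4.1. The linking number of two lines

Choose an orthonormal basis $e_0,\dots,e_3$ of $V$ with $e_0\in\ell\subset\operatorname{span}(e_0,e_3)$ and $n\wedge n'=\sin\theta\;e_1\wedge e_2$. Use Fermi coordinates
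$$x=\cosh r\;p(t)+\sinh r\;\nu(\vartheta),\qquad p=\cosh t\,e_0+\sinh t\,e_3,\quad \nu=\cos\vartheta\,e_1+\sin\vartheta\,e_2 .$$
On $\mathbb H^3\setminus\ell$ define an $\mathfrak h$-valued 1-form $\Omega_\ell$ by
$$2\pi\,\Omega_\ell=(e_1\wedge e_2)\,d\vartheta-(e_0\wedge e_3)\,dt+d(p\wedge\nu)=(p+\nu)\wedge(\nu'\,d\vartheta-p'\,dt).\tag{4.1}$$
This form is closed and depends only on $\ell$. It represents an infinitesimal change of cone angle, as in [HK].

We have $p+\nu=e^{-r}(x+\partial_rx)$. So the coefficients of $\Omega_\ell$ in the orthonormal Fermi frame are constant multiples of $e^{-r}/\sinh r$ and $e^{-r}/\cosh r$. Hence $\Omega_\ell$ and all its derivatives are $O(e^{-2r})$ as $r\to\infty$.

Put
$$\varphi_\ell=\alpha_\Pi\wedge\alpha_{\Pi'}=\sin\theta\;df_n\wedge df_{n'}\otimes e_1\wedge e_2 .$$
The scalar form $df_n\wedge df_{n'}$ is pulled back from the $(e_1,e_2)$-plane. There it has integral 1 and is supported in a disc of radius $O(\delta)$. Choose a primitive $\eta$ on that plane which equals $d\vartheta/2\pi$ outside such a disc. Choose a function $u(r)$ equal to $0$ near $r=0$ and to $1$ outside the disc. Then
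$$b_\ell=\sin\theta\Big((e_1\wedge e_2)\,\eta+\tfrac1{2\pi}\big(-(e_0\wedge e_3)\,dt+d(u\,p\wedge\nu)\big)\Big)$$
is smooth and invariant under translations along $\ell$. It satisfies
$$db_\ell=\varphi_\ell,\qquad b_\ell=\sin\theta\;\Omega_\ell\ \text{ outside a thin tube},\qquad\langle b_\ell\wedge\varphi_\ell\rangle=0.\tag{4.2}$$
The last identity holds because $\eta\wedge d\eta=0$, while $e_0\wedge e_3$ and $p\wedge\nu$ are orthogonal to $e_1\wedge e_2$.

Let $\ell'$ be a line whose closure in $\overline{\mathbb H^3}$ misses that of $\ell$. Orient it, let $(v_1,v_2)$ be a positively oriented orthonormal basis of $\ell'^\perp\subset V$, and define
$$\lambda(\ell,\ell')=\int_{\ell'}\langle\Omega_\ell,\ v_1\wedge v_2\rangle .$$
This number does not depend on the orientation of $\ell'$, and it is invariant under $SO_0(3,1)$. It is symmetric, because a half-turn exchanges the two lines.

Take a complex coordinate on the sphere in which $\ell$ joins $0$ to $\infty$. Write the ratio of the endpoints of $\ell'$ as $e^{2\zeta}$, with $\zeta=a+i\beta$ and $|\beta|<\pi/2$.

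**Lemma 4.2.** *We have*
$$\lambda(\ell,\ell')=\pm\frac{\beta\sinh2a-a\sin2\beta}{2\pi(\sinh^2a+\sin^2\beta)}=\pm\frac1\pi\operatorname{Im}(\zeta\coth\zeta).$$
*In particular, $\lambda\ne0$ if $\zeta^2\notin\mathbb R$, and $\lambda\to0$ as $d(\ell,\ell')\to\infty$.*

This is a complex-distance analogue of the kernel in Riera's formula [Ri].

*Proof.* Normalize the endpoints of $\ell'$ to be $p(a)+\nu(\beta)$ and $p(-a)+\nu(-\beta)$. The first expression in (4.1) gives
$$\pi\int_{\ell'}\Omega_\ell=\beta\,e_1\wedge e_2-a\,e_0\wedge e_3+\cosh a\sin\beta\;e_0\wedge e_2-\sinh a\cos\beta\;e_1\wedge e_3 .$$
The vectors $\cos\beta\,e_0+\cosh a\,e_1$ and $\sinh a\,e_2-\sin\beta\,e_3$ form an orthogonal basis of $\ell'^\perp$. Each has squared norm $\sinh^2a+\sin^2\beta$. Pairing their wedge with the display gives $\beta\sinh a\cosh a-a\sin\beta\cos\beta$, which proves the formula.

If $a\beta\ne0$, then $\frac{\sinh2a}{2a}>1>\frac{\sin2\beta}{2\beta}$, so $\lambda\neq0$. Finally, $\zeta\to0$ as the distance tends to infinity. ∎

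### 4.2. Placing copies of the two planes

Let $\hat A$ and $\hat A'$ be the stabilizers of $n$ and $n'$ in $\Gamma$. They are quasiconvex closed surface groups.

The $\Gamma$-orbit of a closed plane is locally finite. It follows that the stabilizers of two crossing closed planes have a common subgroup acting cocompactly on the line of intersection. Thus $C=\hat A\cap\hat A'$ is generated by a translation $c$ along $\ell$. It is the full stabilizer of $\ell$ in each of $\hat A$ and $\hat A'$, so it is malnormal in both.

We use three published results.

* **Gitik [Gi, Theorem 1].** Let $\hat A,\hat A'$ be quasiconvex subgroups of a hyperbolic group, with intersection $C$. Let $A\subset\hat A$ and $A'\subset\hat A'$ be finite-index subgroups containing $C$, all of whose elements outside $C$ are sufficiently long. Then $\langle A,A'\rangle=A*_CA'$, and this subgroup is quasiconvex.
* **Scott [Sco].** Finitely generated subgroups of surface groups are separable.
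* **Agol [Ag].** Finitely generated subgroups $H\subset\Gamma$ are separable. Equivalently, each compact subset of $H\backslash\mathbb H^3$ embeds in some intermediate finite cover of $M$.

By the first two results, we can fix $A$ and $A'$ such that $H_0=A*_CA'$ is quasiconvex in $\Gamma$. Its Euler characteristic is negative, so it has infinite index. Its domain of discontinuity is therefore nonempty.

Choose a small closed half-space $B\subset\overline{\mathbb H^3}$ that is disjoint from $\overline\Pi\cup\overline{\Pi'}$ and from its own translates under $H_0\setminus\{1\}$. Let $E$ be the closure of its complement.

**Lemma 4.3.** *There is $g\in\Gamma$ with $gE\cap E=\emptyset$ and $\lambda(\ell,g\ell)\ne0$.*

*Proof.* A loxodromic $\gamma\in PSL_2(\mathbb C)$ with multiplier $\mu$ satisfies $(\operatorname{tr}^2\gamma-2)^2=\mu^2+2+\mu^{-2}$. By Borel's density theorem, $\Gamma$ is Zariski dense in this group viewed over $\mathbb R$. So some $\gamma\in\Gamma$ has $\mu^2\notin\mathbb R$. After conjugating in $\Gamma$, we may assume both fixed points of $\gamma$ lie in the interior of $B$. Then $\gamma^kE\cap E=\emptyset$ for large $k$.

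Choose a coordinate in which $\gamma(w)=\mu w$ with $|\mu|>1$. The endpoints $w_1,w_2$ of $\ell$ differ from $0$ and $\infty$. The invariant $\zeta_k$ of the pair $(\ell,\gamma^k\ell)$ satisfies
$$e^{2\zeta_k}=\frac{(\mu^kw_1-w_1)(\mu^kw_2-w_2)}{(\mu^kw_1-w_2)(\mu^kw_2-w_1)}=1+\frac{(w_1-w_2)^2}{w_1w_2}\,\mu^{-k}+O(|\mu|^{-2k}).$$
Hence $\zeta_k^2/\zeta_{k+1}^2\to\mu^2$, and $\zeta_k^2\notin\mathbb R$ for infinitely many $k$. Apply Lemma 4.2. ∎

Fix this $g$, and put $\lambda_0=\lambda(\ell,g\ell)$. Choose a nontrivial $\gamma_1\in\Gamma$ whose fixed points lie outside $E\cup gE$. For a large integer $k$ and $1\le i\le N$, set
$$g_{2i-1}=\gamma_1^{ik},\qquad g_{2i}=\gamma_1^{ik}g .$$
Write $\ell_j=g_j\ell$ and $c_j=g_jcg_j^{-1}$ for $1\le j\le 2N$. The sets $g_jE$ are pairwise disjoint. By ping-pong, the groups $g_jH_0g_j^{-1}$ generate their free product.

Define a symmetric matrix $\Lambda$ by $\Lambda_{jj}=0$ and $\Lambda_{ij}=\lambda(\ell_i,\ell_j)$ for $i\neq j$. Then
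$$\Lambda_{2i-1,2i}=\Lambda_{2i,2i-1}=\lambda_0,\qquad\text{and all other entries tend to }0\text{ as }k\to\infty.\tag{4.3}$$
We now fix the $g_j$ so that these other entries are as small as desired.

### 4.3. Linking numbers in a Schottky manifold

Put $\Sigma_q=\langle c_1^q,\dots,c_{2N}^q\rangle$ and $N_q=\Sigma_q\backslash\mathbb H^3$. Fix $q_0$ so large that $\Sigma_{q_0}$ is a Schottky group on these generators and the $\ell_j$ project to disjoint simple closed geodesics in $N_{q_0}$. Choose $\delta$ so small that the tubes in (4.2) are embedded and disjoint there. For multiples $q$ of $q_0$, define forms on $N_q$ by
$$\varphi_i=\sum_{h\in\Sigma_q/\langle c_i^q\rangle}(hg_i)\cdot\varphi_\ell,\qquad b_i=\sum_{h\in\Sigma_q/\langle c_i^q\rangle}(hg_i)\cdot b_\ell .$$
Each $\varphi_i$ has compact support.

**Lemma 4.4.** *Each $b_i$ is a smooth $L^2$ form on $N_q$ with $db_i=\varphi_i$. Moreover,*
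$$\lim_{q\to\infty}\int_{N_q}\langle b_i\wedge\varphi_j\rangle=\sin^2\theta\;\Lambda_{ij}.$$

*Proof.* Fix $q$ and a point $o\in\ell_i$. The group $\langle c_i^q\rangle$ acts cocompactly on $\ell_i$. By the decay of $\Omega_\ell$, the series for $b_i$ and each of its derivatives is therefore dominated by a multiple of
$$S(x)=\sum_{h\in\Sigma_q}e^{-2d(x,ho)}.$$
This Poincaré series converges locally uniformly, because $\Sigma_q$ has nonempty domain of discontinuity.

The convex core of $N_q$ is compact, so $S$ is bounded on the convex hull of the limit set. If $x$ is at distance $R$ from the hull, with nearest point $\bar x$, then $\cosh d(x,ho)\ge\cosh R\,\cosh d(\bar x,ho)$. Hence $S(x)=O(e^{-2R})$. The $R$-neighbourhood of the core has volume $O(e^{2R})$, so $b_i\in L^2(N_q)$.

On the tube about $\ell_j$, the summand of $b_i$ belonging to a line $h\ell_i\ne\ell_j$ is the closed form $\sin\theta\,\Omega_{h\ell_i}$. When $i=j$, the summand belonging to $\ell_j$ contributes nothing, by (4.2). Integrating over the normal discs and unfolding along $\ell_j$ gives the absolutely convergent series
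$$\int_{N_q}\langle b_i\wedge\varphi_j\rangle=\sin^2\theta\sum_{h\in\langle c_j^q\rangle\backslash\Sigma_q/\langle c_i^q\rangle}\lambda(h\ell_i,\ell_j),$$
where the trivial double coset is omitted if $i=j$.

The double cosets are represented uniquely by the reduced words in the generators of $\Sigma_q$ that neither begin with $c_j^{\pm q}$ nor end with $c_i^{\pm q}$. So the series for $q$ is a subseries of the series for $q_0$. Each nonempty word is absent once $q$ is large. Dominated convergence finishes the proof. ∎

Fix a large $q$.

### 4.4. Passing to a finite cover

By Scott's theorem there are decreasing sequences of finite-index subgroups $A_k\subset A$ and $A_k'\subset A'$ with
$$A_k\cap C=A'_k\cap C=\bigcap_kA_k=\bigcap_kA_k'=\langle c^q\rangle .$$
Let $L_k$ be the group generated by all the $g_jA_kg_j^{-1}$ and $g_jA'_kg_j^{-1}$. By normal forms, $L_k$ is the free product of the groups
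$$g_j\big(A_k*_{\langle c^q\rangle}A_k'\big)g_j^{-1},\qquad 1\le j\le 2N,$$
and $\bigcap_kL_k=\Sigma_q$.

We determine how the $L_k$-translates of the planes intersect. In the Bass–Serre tree of this splitting, attach the plane $hg_j\Pi$ to the vertex $h\,g_jA_kg_j^{-1}$, and the plane $hg_j\Pi'$ to the vertex $h\,g_jA'_kg_j^{-1}$. Each of these vertex groups acts cocompactly on its plane.

If the planes of two distinct vertices meet, their vertex groups have infinite intersection. Free factors are malnormal, and $\langle c^q\rangle$ is malnormal in $A_k$ and in $A_k'$. So the two vertices must be the endpoints of a single edge $h\langle c_j^q\rangle$, and the planes are $hg_j\Pi$ and $hg_j\Pi'$.

Consequently $g_j\Pi$ and $g_j\Pi'$ project to embedded closed surfaces $S_{2j-1}$ and $S_{2j}$ in $L_k\backslash\mathbb H^3$. These two meet exactly in the closed geodesic $\langle c_j^q\rangle\backslash\ell_j$. There are no other intersections among the $4N$ surfaces.

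Choose a compactly supported function $\phi$ on $N_q$ with $|d\phi|\le1$, equal to 1 on a large compact set containing the supports of the $\varphi_i$. Since $b_i\in L^2$, we can make each $\|d\phi\wedge b_i\|_{L^2}$ as small as we wish.

Because $\bigcap L_k=\Sigma_q$, a compact neighbourhood of $\operatorname{supp}\phi$ embeds in $L_k\backslash\mathbb H^3$ for large $k$. Fix such a $k$. By Agol's theorem, the union of this neighbourhood with compact neighbourhoods of the surfaces, containing the supports of their bending forms, embeds in a finite cover $M'$ of $M$.

We may thus regard $\varphi_i$, $\phi b_i$, and the bending forms $\alpha_1,\dots,\alpha_{4N}$ as forms on $M'$. They satisfy $\alpha_{2j-1}\wedge\alpha_{2j}=\varphi_j$, and the products of all other pairs of the $\alpha_i$ vanish. Therefore
$$Q\Big(\sum s_i\alpha_i\Big)=4\sum_{i,j=1}^{2N}s_{2i-1}s_{2i}\,s_{2j-1}s_{2j}\,\operatorname{Lk}_{M'}(\varphi_i,\varphi_j).\tag{4.4}$$

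The form $d\phi\wedge b_i=d(\phi b_i)-\varphi_i$ is closed on $M'$. So $\phi b_i-D(d\phi\wedge b_i)$ is a primitive of $\varphi_i$, and (2.1) gives
$$\Big|\operatorname{Lk}_{M'}(\varphi_i,\varphi_j)-\int_{N_q}\langle b_i\wedge\varphi_j\rangle\Big|\le C_0\,\|d\phi\wedge b_i\|_{L^2}\,\|\varphi_j\|_{L^2}.$$
The right side is independent of $M'$, and it is as small as we wish.

We have chosen, in order, the $g_j$, then $q$, then $\phi$, and finally $M'$. By (4.3), Lemma 4.4 and (4.4), these choices prove Proposition 4.1 with $c_0=8\lambda_0\sin^2\theta$. ∎

### 4.5. Proofs of Theorem B and Corollary C

*Proof of Theorem B.* Let $N$ be twice the number of quartic monomials in $x_1,\dots,x_m$. Define a linear injection $T_0:\mathbb R^m\to\mathbb R^{4N}$ by assigning to each monomial $x_ax_bx_cx_d$ the two blocks of coordinates
$$(x_a,x_b,x_c,x_d),\qquad(-x_a,x_b,x_c,x_d).$$
Then $Q_0\circ T_0=0$. Rescaling one coordinate in a block produces the corresponding monomial. So the map $T\mapsto Q_0\circ T$, from linear maps to quartic forms, is a submersion at $T_0$.

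By the implicit function theorem, for every quartic $Q'$ near $Q_0$ and every small $t>0$ there is an injective $T$ with $Q'\circ T=t^4\Phi$. Take $Q'(s)=Q(\sum s_i\alpha_i)$ from Proposition 4.1.

The partial derivatives of $Q_0$ are linearly independent, so those of $Q'$ are too. Since $Q$ depends only on cohomology classes, the classes $[\alpha_i]$ are linearly independent. The required injection is
$$\iota(x)=t^{-1}\sum_i(Tx)_i\,[\alpha_i].\qquad∎$$

*Proof of Corollary C.* Apply Theorem B to $\Phi=\sum x_i^4$. The algebraic cone $\{dQ=0\}$ meets the image of $\iota$ only at $0$. By Proposition 2.1 it contains all limit classes. This proves (1).

By (2.2), the same cone contains the tangent cone of $\mathcal K$ at $0$. Each $[\alpha_i]$ is tangent to a curve in $\mathcal K$, but some linear combination of these classes lies outside the cone. Hence $\mathcal K$ is not a $C^1$ submanifold at $0$.

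Finally, extend $\kappa$ holomorphically. On the complexified image of $\iota$, equation (2.2) turns $\kappa=0$ into the conditions $x_i^3=O(|x|^4)$ for all $i$. So $0$ is an isolated zero on an $m$-dimensional complex subspace. The complex zero set of $\kappa$ therefore has codimension at least $m$ at $0$, and so does $\mathcal K$. This proves (2). ∎
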